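\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\Prob}{\mathrm{Prob}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

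\title[Joint equidistribution in an isogeny class]{Joint equidistribution of isogenous elliptic curves at several places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\overline{\Q}$ which is supersingular at places above finitely many distinct primes. We prove that, for $N$ in a set of density one, the curves related to $E$ by a cyclic isogeny of degree $N$ equidistribute in the product of the complex modular curve and the corresponding supersingular loci. No complex multiplication and no congruence condition is required, and the number of places is arbitrary. Simultaneous reduction is surjective for all but $X(\log\log X)^{O(1)}/\log X$ degrees $N\leq X$. The proof turns a Hecke orbit into a product of independent random isogenies and then uses growth in finite linear groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
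\tableofcontents

\section{Introduction}

\subsection{Simultaneous reduction in an isogeny class}
Let $E$ be an elliptic curve over $\overline{\Q}$. For $N\geq1$ let $\cC_N$ be the set of its cyclic subgroups of order $N$, so that $|\cC_N|=N\prod_{\ell\mid N}(1+1/\ell)$. The quotients $E/C$ with $C\in\cC_N$ make up the $N$-th Hecke orbit of $E$.

Fix distinct primes $p_1,\dots,p_s$ and embeddings of $\overline{\Q}$ into $\Cc$ and into each $\overline{\Q}_{p_i}$. We suppose that $E$ has supersingular reduction at the $s$ finite places so obtained; every curve isogenous to $E$ then has the same property. By a theorem of Elkies \cite{Elk}, $s$ can be taken as large as we please if $j(E)\in\Q$.

Let $Y_0=\SL_2(\Z)\backslash\Hh$, with its hyperbolic probability measure $\nu_0$. For $1\leq i\leq s$ let $Y_i$ be the finite set of supersingular curves over $\overline{\F}_{p_i}$ up to isomorphism, with the probability measure $\nu_i$ proportional to $1/|\mathrm{Aut}|$. Put $\nu=\nu_0\otimes\dots\otimes\nu_s$. Taking complex points and reductions of $E/C$ defines a map
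\[
\red=(\red_0,\dots,\red_s):\cC_N\longrightarrow Y_0\times Y_1\times\dots\times Y_s.
\]

Each coordinate is well understood. Equidistribution in $Y_0$ is the theorem on Hecke points, see Clozel, Oh and Ullmo \cite{COU}, and Richard \cite{Ric} for Galois orbits. Equidistribution in a single $Y_i$ is proved by Menares \cite{Men}, and was refined $p$-adically by Herrero, Menares and Rivera-Letelier \cite{HMR}. We ask whether the coordinates are independent. In particular, can one prescribe all the reductions of $E/C$ as well as the degree $N$?

\begin{theorem}[Prescribed reductions]\label{thm:surj}
There is $A=A(s)$ such that, for all but $O(X(\log\log X)^A/\log X)$ integers $N\leq X$, the following holds. For every $(E_1,\dots,E_s)\in Y_1\times\dots\times Y_s$ there is $C\in\cC_N$ with
\[
\red_i(C)=E_i\qquad(i=1,\dots,s).
\]
\end{theorem}

This comes from a quantitative statement which also involves the complex place. A \emph{test function} will mean a product $F=F_0\otimes\dots\otimes F_s$ of functions $F_i:Y_i\to[-1,1]$, where $F_0$ is $1$-Lipschitz for the hyperbolic metric. Let $\mu_N$ be the image under $\red$ of the uniform probability measure on $\cC_N$.

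\begin{theorem}\label{thm:main}
There is $A=A(s)$ such that for every test function $F$ and all large $X$,
\[
\sum_{N\leq X}|\mu_N(F)-\nu(F)|\ll\frac{X(\log\log X)^A}{\log X}.
\]
The implied constant depends only on $p_1,\dots,p_s$ and on the point $E(\Cc)\in Y_0$. In particular $\mu_N\to\nu$ weakly as $N\to\infty$ in a set of density one.
\end{theorem}

When $E$ has no complex multiplication, the same is true for each Galois orbit in $\cC_N$; see Corollary~\ref{cor:galois}.

\begin{remark}
The earlier results on several places that we know of concern CM points. Vatsal \cite{Vat} and Cornut \cite{Cor}, see also \cite{CV}, use Ratner's theorems. This requires a growing power of a fixed prime in the degree, and so applies to a set of degrees of density zero. Aka, Luethi, Michel and Wieser \cite{ALMW} treat CM orders of growing discriminant with two fixed split primes, by means of the classification of joinings of Einsiedler and Lindenstrauss \cite{EL}. Zhang \cite{Zha} applies this classification to Hecke orbits of Heegner points. For two factors there is an approach through $L$-functions, due to Blomer and Brumley \cite{BB} and to Blomer, Brumley and Radziwi\l\l{} \cite{BBR}.

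In the CM case one torus embeds in all the quaternion algebras involved and acts on the whole picture. For a general $E$ there is no such torus. The Tate modules of the various reductions are identified with one another through $E$, but nothing useful is known about these identifications. Our proof allows them to be arbitrary.
\end{remark}

\begin{remark}
We expect that $\mu_N\to\nu$ along all integers, but we do not prove this. The argument needs $N$ to have a certain bounded number of large, well separated prime factors, and says nothing about prime $N$. Up to a power of $\log\log X$, the exceptional set in Theorem~\ref{thm:surj} is no larger than the set of primes.
\end{remark}

\subsection{Reduction to coupled Hecke orbits}\label{sec:coupled}
A \emph{framed tuple} $\bE$ consists of curves $E_i\in Y_i$ for $0\leq i\leq s$, together with isomorphisms
\[
\iota_{\ell,i}:\F_\ell^2\longrightarrow E_i[\ell]
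\]
for all primes $\ell\notin\{p_1,\dots,p_s\}$. No relation between the curves or between the frames is assumed. Let $n$ be squarefree and prime to $p_1\cdots p_s$. For $\lambda=(\lambda_\ell)\in\prod_{\ell\mid n}\Pj^1(\F_\ell)$ set
\[
\bE/\lambda=\Big(E_i\Big/\bigoplus_{\ell\mid n}\iota_{\ell,i}(\lambda_\ell)\Big)_{0\leq i\leq s},
\]
and let $T_nF(\bE)$ be the average of $F(\bE/\lambda)$ over all $\lambda$. The same $\lambda$ is used in every coordinate.

Now let $C'\in\cC_{M'}$ and $E'=E/C'$. Choose a basis of $E'[\ell]$ for each $\ell$. Reduction is an isomorphism on torsion of order prime to the residue characteristic, and it commutes with quotients by subgroups of such order. Hence the complex points and the reductions of $E'$ form a framed tuple $\bE_{C'}$. If $n$ is as above and prime to $M'$, then $\cC_{M'n}=\cC_{M'}\times\cC_n$ and
\begin{equation}\label{eq:split}
\mu_{M'n}(F)=\frac1{|\cC_{M'}|}\sum_{C'\in\cC_{M'}}T_nF(\bE_{C'}).
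\end{equation}

\subsection{Equidistribution of coupled Hecke orbits}
Let $\cF\subset\Hh$ be the closed standard fundamental domain, and put $E_\tau=\Cc/(\Z+\tau\Z)$. The \emph{height} of a point of $Y_0$ is defined by $\hgt(E_\tau)=\operatorname{Im}\tau$ for $\tau\in\cF$. Throughout we set
\[
D=1000(s+1).
\]

\begin{theorem}[Coupled Hecke orbits]\label{thm:coupled}
There is $t=t(s)$ with the following property. Let $P$ be large in terms of $p_1,\dots,p_s$, and let $q_1>\dots>q_t$ be primes with
\begin{equation}\label{eq:chain}
q_t\geq P^D,\qquad q_j\geq q_{j+1}^D\quad(1\leq j<t),\qquad\log q_1\leq P^{1/10}.
\end{equation}
Put $Q=q_1\cdots q_t$. For every framed tuple $\bE$ with $\hgt(E_0)\leq P^{1/8}$ and every test function $F$,
\[
\sum_{\substack{P<p\leq2P\\ p\text{ prime}}}|T_{pQ}F(\bE)-\nu(F)|\ll P^{7/8},
\]
where the implied constant depends only on $p_1,\dots,p_s$.
\end{theorem}

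To prove this we take the quotients one prime at a time, in the order $q_1,\dots,q_t,p$. Each of the first $t$ steps multiplies the frames at $p$ by a tuple of isogenies. If the resulting frames are close to uniform in $\PGL_2(\F_p)^{s+1}$, a variance computation shows that the last step makes the coordinates independent.

The steps are not independent, since each one changes the frames at all the later primes. However, the step at $q_j$ has $q_j+1$ outcomes, while the data that it hands on to the later steps take at most $O(q_j^{0.01})$ values. After conditioning on these data, the steps are exactly independent and each of them retains most of its outcomes. Such a step cannot concentrate on the graph of an isomorphism between two coordinates, because the quaternion algebras are distinct. The flattening method of Bourgain and Gamburd \cite{BoG} then applies modulo most primes $p$.

Distinctness of the algebras serves the same purpose in \cite{ALMW}, where it excludes nontrivial joinings. The passage from characteristic zero to most primes by counting prime divisors is the principle of Gallagher's larger sieve \cite{Gal}, and was used for expansion by Breuillard and Gamburd \cite{BrG}.

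\subsection{Structure of the paper}
Section~\ref{sec:background} collects three estimates that involve only one coordinate, and Section~\ref{sec:reference} describes isogenies as points of fixed quaternary lattices. In Section~\ref{sec:deduction} we derive Theorems~\ref{thm:surj} and \ref{thm:main} from Theorem~\ref{thm:coupled}. The conditioning is carried out in Section~\ref{sec:walk}, and the flattening in Section~\ref{sec:flat}. Theorem~\ref{thm:coupled} is proved in Section~\ref{sec:proof}. Section~\ref{sec:refine} treats Galois orbits and rates.

\section{Notations and background}\label{sec:background}

The letters $\ell,p,q$ denote primes. Implied constants may depend on $p_1,\dots,p_s$, hence on $s$ and $t$. In Sections~\ref{sec:deduction} and \ref{sec:refine} they may also depend on $E$. For a function $\mu$ on a finite group we write $\|\mu\|_2^2=\sum_g|\mu(g)|^2$ and $\tilde\mu(g)=\mu(g^{-1})$.

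\subsection{Hecke operators on one factor}
For $p\notin\{p_1,\dots,p_s\}$ and $E'\in Y_i$, let $T_pF_i(E')$ be the average of $F_i(E'/C)$ over the subgroups $C$ of order $p$. On functions of mean zero in $L^2(Y_i,\nu_i)$ this operator has norm $O(p^{-1/4})$. For $i=0$ this follows from the known bounds towards the Ramanujan conjecture, see \cite{COU}. For $i\geq1$ it follows from the Ramanujan bound in weight two, see \cite{Men}.

\begin{lemma}\label{lem:hecke}
Let $F$ be a test function and $E'\in Y_i$. If $i=0$, assume $\hgt(E')\leq p^{1/8}$. Then $T_pF_i(E')=\nu_i(F_i)+O(p^{-1/8})$.
\end{lemma}

\begin{proof}
For $i\geq1$ the space is finite and the $L^2$ bound suffices. For $i=0$ put $\rho=p^{-1/8}$. The function $T_pF_0$ is $1$-Lipschitz, being an average of translates of $F_0$ by isometries of $\Hh$. Since $\hgt(E')\leq1/\rho$, the ball of radius $\rho$ about $E'$ in $Y_0$ has measure $\gg\rho^2$. Averaging over this ball and applying the Cauchy--Schwarz inequality bounds the error by $O(\rho+\rho^{-1}p^{-1/4})$.
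\end{proof}

\subsection{Hecke points in the cusp}

\begin{lemma}\label{lem:cusp}
Let $E'\in Y_0$ and $T\geq1$. The proportion of cyclic subgroups $C\subset E'$ of order $M$ with $\hgt(E'/C)>T$ is $O(\hgt(E')/T)$. If $M=q$ is prime and $\hgt(E')\leq T$, it is $O(1/q+1/T)$.
\end{lemma}

\begin{proof}
Write $E'=\Cc/\Lambda$ with $\Lambda$ of covolume one. Let $n(R)$ count the primitive $v\in\Lambda$ with $|v|^2<R$. Then $n(R)\ll1+R$, and $n(R)=0$ for $R\leq1/\hgt(E')$. Hence $n(R)\ll\hgt(E')R$.

The subgroups $C$ correspond to the sublattices $\Lambda'\subset\Lambda$ with cyclic quotient of order $M$, in such a way that $E'/C\simeq\Cc/\Lambda'$. If this curve has height greater than $T$, then $\Lambda'$ has a primitive vector of squared length less than $M/T$. This vector is $ev$, with $e\mid M$ and $v$ primitive in $\Lambda$. A given $ev$ is primitive in exactly $e$ sublattices of index $M$. The number of $C$ in question is therefore at most
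\[
\sum_{e\mid M}e\,n\Big(\frac{M}{e^2T}\Big).
\]
The first claim follows since $\sum_{e\mid M}M/e\ll M\prod_{\ell\mid M}(1+1/\ell)$. In the second case the term $e=q$ vanishes, and the term $e=1$ is $O(1+q/T)$.
\end{proof}

\subsection{Integral points on sections of a quadric}
We use the following theorem of Pila \cite{Pil}. A geometrically irreducible affine variety over $\Q$ of dimension $m$ and degree $d$ in $\mathbb{A}^k$ has $O_{d,k,\varepsilon}(B^{m-1+1/d+\varepsilon})$ integral points of norm at most $B$.

\begin{lemma}\label{lem:pila}
Let $\mathsf{Q}$ be a nondegenerate rational quadratic form in four variables. Let $f\neq0$ be a rational form of degree one or two in the same variables. Then, uniformly in $\mathsf{Q}$, $f$, $q$ and $B\geq1$,
\[
|\{x\in\Z^4:\ \|x\|\leq B,\ \mathsf{Q}(x)=q,\ f(x)=0\}|\ll_\varepsilon B^{3/2+\varepsilon}.
\]
\end{lemma}

\begin{proof}
The projective closure of $V=\{\mathsf{Q}=q\}$ is a smooth quadric in $\Pj^4$. So $V$ is geometrically irreducible and contains no plane. The cone over $V$ is Zariski dense in $\mathbb{A}^4$, so the homogeneous polynomial $f$ does not vanish on $V$. Thus $V\cap\{f=0\}$ has at most two geometric components, each a surface of degree between $2$ and $4$. Pila's theorem applies to those defined over $\Q$. The rational points of any other component also lie on its conjugate, hence on an algebraic set of bounded degree and dimension at most one. Such a set contributes $O(B)$ points.
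\end{proof}

\section{Reference curves and isogenies}\label{sec:reference}

Let $P$ be large and put $\eta=P^{-1/8}$. In each coordinate we fix a finite set $R_i$, indexing \emph{reference curves} $E_a$. To $a,b\in R_i$ we attach a lattice $L(a,b)$ of rank four, consisting of homomorphisms $E_a\to E_b$, with a quadratic form $\deg$.

\subsection{The supersingular coordinates}
For $i\geq1$ we take $R_i=Y_i$ and $L(a,b)=\Hom(E_a,E_b)$ with the degree form. We fix, once and for all, a $\Z$-basis of each of these finitely many lattices. The space $L(a,b)\otimes\Q$ is similar to the norm form of the quaternion algebra ramified at $p_i$ and $\infty$; see \cite[Ch.~42]{Voi}. It is therefore positive definite, and it is anisotropic over $\Q_\ell$ exactly when $\ell=p_i$.

\subsection{The complex coordinate}
Let $R_0$ be a maximal $\eta$-separated subset of $\{\tau\in\cF:\operatorname{Im}\tau\leq1/\eta\}$, for the hyperbolic distance $d$ on $\Hh$. Comparing areas gives $|R_0|\ll\eta^{-2}$. Using the basis $(1,\tau)$, we identify every $E_\tau$ with $\R^2/\Z^2$ as a real torus. We take $L(a,b)=\Mat_2(\Z)$ and $\deg=\det$. This form is isotropic over every $\Q_\ell$.

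For $\gamma\in\Mat_2(\Z)$ of positive determinant and $\tau\in\Hh$, there is a unique $\gamma\star\tau\in\Hh$ for which $\gamma:E_\tau\to E_{\gamma\star\tau}$ is holomorphic. The map $\tau\mapsto\gamma\star\tau$ is an isometry, and $E_\tau/\ker\gamma\simeq E_{\gamma\star\tau}$.

\subsection{Common properties}
Comparing the primes at which the forms are anisotropic, we obtain the following fact. It is our only use of the assumption that the $p_i$ are distinct.

\begin{lemma}\label{lem:distinct}
If $i\neq i'$, $a,b\in R_i$ and $a',b'\in R_{i'}$, then the quadratic spaces $L(a,b)\otimes\Q$ and $L(a',b')\otimes\Q$ are not isometric.
\end{lemma}

Fix a basis of $E_a[\ell]$ for every reference curve and every $\ell\notin\{p_1,\dots,p_s\}$. A homomorphism which kills $E_a[\ell]$ is divisible by $\ell$. So the action on $\ell$-torsion gives a linear isomorphism
\begin{equation}\label{eq:modl}
L(a,b)/\ell L(a,b)\simeq\Mat_2(\F_\ell),
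\end{equation}
compatible with composition. By the Weil pairing, $\det(\gamma\bmod\ell)=c\deg\gamma$, where $c\in\F_\ell^\times$ depends only on $a,b,\ell$.

Finally, let $a\in R_i$, and let $\xi\subset E_a$ be a subgroup of prime order $q\notin\{p_1,\dots,p_s\}$. We fix a \emph{step} from $a$ along $\xi$, that is, an index $b\in R_i$ and an element $\gamma\in L(a,b)$ with
\begin{equation}\label{eq:step}
\ker\gamma=\xi,\qquad\deg\gamma=q,\qquad\|\gamma\|\ll q^{1/2}\eta^{-3/2}.
\end{equation}
For $i\geq1$ we take the quotient isogeny, and the bound holds because $\deg$ is positive definite.

For $i=0$ we choose $\gamma$ with kernel $\xi$, determinant $q$ and $\gamma\star a\in\cF$. If $\operatorname{Im}(\gamma\star a)>1/\eta$, the step is left undefined. Otherwise we choose $b\in R_0$ with
\begin{equation}\label{eq:round}
d(\gamma\star a,b)\leq\eta.
\end{equation}
To check \eqref{eq:step}, note that $\gamma:E_a\to E_{\gamma\star a}$ is multiplication by some $u\in\Cc$ with $|u|^2\operatorname{Im}a=q\operatorname{Im}(\gamma\star a)$. Hence $|u|$ and $|ua|$ are $O(q^{1/2}\eta^{-3/2})$. The entries of $\gamma$ are the coordinates of $u$ and $ua$ in the reduced basis $(1,\gamma\star a)$, so they obey the same bound.

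\section{Joint equidistribution in an isogeny class}\label{sec:deduction}

Here we assume Theorem~\ref{thm:coupled} and deduce the two arithmetic theorems. Let $X$ be large and $(\log X)^{10}\leq z\leq X$.

\subsection{Admissible degrees}
Call $N\leq X$ \emph{admissible} if there are primes $z<p<q_t<\dots<q_1$, each dividing $N$ exactly once, with $q_t\geq p^D$ and $q_j\geq q_{j+1}^D$ for $j<t$.

\begin{lemma}\label{lem:anatomy}
The number of $N\leq X$ which are not admissible is
\[
O\Big(\frac{X(\log z)(\log\log X)^t}{\log X}\Big).
\]
\end{lemma}

\begin{proof}
Discard the $O(X/z)$ integers divisible by the square of a prime greater than $z$. For a remaining $N$, let $r_1$ be its least prime factor greater than $z$, and let $r_{k+1}$ be its least prime factor which is at least $r_k^D$. If $r_{t+1}$ exists, then $N$ is admissible.

Otherwise the prime factors of $N$ greater than $z$ lie in at most $t$ intervals $[r,r^D)$. Each of these lies in an interval $[y,y^{eD})$ with $y=\exp(e^k)$ and $k$ an integer in $[0,\log\log X]$. There are $O((\log\log X)^t)$ choices for the larger intervals. For a fixed choice, all prime factors of $N$ lie in a set $\mathcal{S}$ with $\sum_{\ell\in\mathcal{S}}1/\ell\leq\log\log z+O(1)$. By the upper bound sieve \cite{Hal}, the number of such $N\leq X$ is
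\[
\ll\frac{X}{\log X}\exp\Big(\sum_{\ell\in\mathcal{S}}\frac1\ell\Big)\ll\frac{X\log z}{\log X}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $P$ run over the numbers $2^kz$ with $k\geq0$, so that $\log X\leq P^{1/10}$. Let $\mathcal{M}_P$ be the set of $M\leq X/P$ having prime factors $q_1,\dots,q_t$ which divide $M$ exactly once and satisfy \eqref{eq:chain}. Every admissible $N$ can be written as $pM$, with $P<p\leq2P$, $M\in\mathcal{M}_P$ and $p\nmid M$, for some $P$.

For each $P$ and each $M\in\mathcal{M}_P$, fix one such chain of primes and write $M=M'Q$. By \eqref{eq:split}, for $P<p\leq 2P$ with $p\nmid M$,
\begin{equation}\label{eq:Delta}
|\mu_{pM}(F)-\nu(F)|\leq\Delta(p,M):=\frac1{|\cC_{M'}|}\sum_{C'\in\cC_{M'}}|T_{pQ}F(\bE_{C'})-\nu(F)|.
\end{equation}
The tuples $\bE_{C'}$ do not depend on $p$. By Lemma~\ref{lem:cusp}, the proportion of $C'$ with $\hgt(E/C')>P^{1/8}$ is $O(P^{-1/8})$. We estimate their contribution trivially and apply Theorem~\ref{thm:coupled} to the others. This gives $\sum_{P<p\leq2P}\Delta(p,M)\ll P^{7/8}$, and therefore
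\begin{equation}\label{eq:admissible}
\sum_{\substack{N\leq X\\ \text{admissible}}}|\mu_N(F)-\nu(F)|\leq\sum_P\sum_{M\in\mathcal{M}_P}\sum_{P<p\leq2P}\Delta(p,M)\ll Xz^{-1/8}.
\end{equation}
With $z=(\log X)^{10}$, this and Lemma~\ref{lem:anatomy} prove the estimate, with $A=t+1$.

Choose a countable family of compactly supported test functions whose span is uniformly dense in $C_c(Y_0\times\dots\times Y_s)$. For each of them $\mu_N(F)\to\nu(F)$ along a set of density one. A diagonal argument gives one such set for the whole family. \qed

\subsection{Proof of Theorem \ref{thm:surj}}
Take $F_0=1$, and let $F_i$ be the indicator function of $E_i$ for $i\geq1$. If $(E_1,\dots,E_s)$ is not attained in degree $N$, then $|\mu_N(F)-\nu(F)|=\prod_{i\geq1}\nu_i(E_i)\gg1$. Apply Theorem~\ref{thm:main} to each of the finitely many tuples. \qed

\section{Independence after conditioning}\label{sec:walk}

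We now begin the proof of Theorem~\ref{thm:coupled} and keep its notation. The integer $t$ is the one provided by Proposition~\ref{prop:flatten} below. Subscripts $i$ refer to coordinates and superscripts $j$ to time.

\subsection{The walk}
Let $\lambda_j\in\Pj^1(\F_{q_j})$, for $1\leq j\leq t$, be independent and uniform. For $i\geq1$ identify $E_i$ with a reference curve $E_{a_i^0}$. Write $E_0=E_{\tau^0}$ with $\tau^0\in\cF$, and choose $a_0^0\in R_0$ within $\eta$ of $\tau^0$. In the fixed bases, the frames at $\ell$ become an element $k_\ell^0\in\GL_2(\F_\ell)^{s+1}$.

Suppose that $a^{j-1}$ is defined, as well as $k^{j-1}_\ell$ for $\ell\nmid q_1\cdots q_{j-1}p_1\cdots p_s$. Let $(a_i^j,\gamma_i^j)$ be the step from $a_i^{j-1}$ along the line $k^{j-1}_{q_j,i}\lambda_j$, and put
\[
k_\ell^j=\gamma^jk_\ell^{j-1}\qquad(\ell\nmid q_1\cdots q_jp_1\cdots p_s).
\]
If the step in the complex coordinate is undefined, we say that the walk \emph{stops}. The construction does not involve the prime $p\in(P,2P]$.

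\begin{lemma}\label{lem:track}
The walk stops with probability $O(\eta)$. If it does not stop, then for $P<p\leq2P$ and $\lambda\in\Pj^1(\F_p)$,
\[
F\big(\bE/(\lambda_1,\dots,\lambda_t,\lambda)\big)=\prod_{i=0}^sF_i\big(E_{a_i^t}/k^t_{p,i}\lambda\big)+O(\eta).
\]
\end{lemma}

\begin{proof}
Given the past, $k^{j-1}_{q_j,0}\lambda_j$ is a uniform line. By Lemma~\ref{lem:cusp} with $T=1/\eta$, the walk stops at time $j$ with probability $O(\eta)$.

By induction, $\gamma_i^j\cdots\gamma_i^1$ has kernel $\bigoplus_{m\leq j}\iota_{q_m,i}(\lambda_m)$ and carries the remaining frames to $k^j_{\ell,i}$. So the factors with $i\geq1$ agree exactly. For $i=0$ put $\tau^j=\gamma_0^j\star\tau^{j-1}$. The true factor is $F_0(E_{\tau^t}/k^t_{p,0}\lambda)$, and \eqref{eq:round} gives $d(\tau^t,a_0^t)\leq(t+1)\eta$. Dividing $E_{\tau^t}$ and $E_{a_0^t}$ by the same subgroup of $\R^2/\Z^2$ applies the same isometry to both points. Since $F_0$ is $1$-Lipschitz, the claim follows.
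\end{proof}

\subsection{States and trajectories}
The \emph{state} at time $j$ is
\[
\sigma^j=\big(a^j,\ (k^j_{q_m})_{j<m\leq t}\big),
\]
or a special absorbing symbol if the walk has stopped. Both $\sigma^j$ and $\gamma^j$ are functions of $\sigma^{j-1}$ and $\lambda_j$ alone, and $\sigma^0$ is deterministic.

Given a trajectory $\sigma=(\sigma^1,\dots,\sigma^t)$, let $\Lambda_j$ be the set of $\lambda_j$ which lead from $\sigma^{j-1}$ to $\sigma^j$. Call $\sigma$ \emph{regular} if it does not stop and $|\Lambda_j|\geq q_j^{0.98}$ for all $j$.

\begin{proposition}\label{prop:indep}
The trajectory is regular with probability $1-O(\eta)$. Conditionally on a regular trajectory, $\gamma^1,\dots,\gamma^t$ are independent, and each $\gamma_i^j$ is uniform on a set of at least $q_j^{0.98}$ elements of the fixed lattice $L(a_i^{j-1},a_i^j)$.
\end{proposition}

\begin{proof}
By \eqref{eq:chain}, $\prod_{m>j}q_m\leq q_j^{1/(D-1)}$ and $\eta^{-2}\leq q_j^{1/D}$. The number of possible values of $\sigma^j$ is therefore
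\[
\ll\eta^{-2}\prod_{m>j}q_m^{4(s+1)}\leq q_j^{0.01}.
\]
Given $\sigma^{j-1}$, the states reached by fewer than $q_j^{0.98}$ values of $\lambda_j$ thus have total probability $O(q_j^{-0.01})=O(\eta)$. Together with Lemma~\ref{lem:track}, this proves the first claim.

The event that the trajectory equals $\sigma$ is the product set $\Lambda_1\times\dots\times\Lambda_t$. Conditionally on it, the $\lambda_j$ are independent and uniform on the $\Lambda_j$, and $\gamma^j$ is a function of $\lambda_j$ only. The map $\lambda_j\mapsto\gamma_i^j$ is injective, because $\gamma_i^j$ has kernel $k^{j-1}_{q_j,i}\lambda_j$ and the matrix $k^{j-1}_{q_j,i}$ is part of $\sigma^{j-1}$.
\end{proof}

\section{Flatness modulo most primes}\label{sec:flat}

For $p\geq5$ put $G=\PGL_2(\F_p)^{s+1}$ and $G^+=\PSL_2(\F_p)^{s+1}$. A subgroup of $G$ is \emph{small} if it does not contain $G^+$. A probability measure $\mu$ on $G$ is \emph{spread} if $\mu(xH)\leq p^{-1/20}$ for every $x\in G$ and every small subgroup $H$.

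\subsection{Cosets of small subgroups}

\begin{lemma}\label{lem:cosets}
Let $H$ be small, $x\in G$ and $d_0,\dots,d_s\in\F_p^\times$. Let $Z$ be the set of $(\gamma_i)\in\GL_2(\F_p)^{s+1}$ with $\det\gamma_i=d_i$ for all $i$ and with image in $xH$. Then at least one of the following holds.
\begin{enumerate}
\item The projection of $Z$ to some coordinate is covered by $60$ hyperplanes of $\Mat_2(\F_p)$.
\item The projection of $Z$ to some pair of coordinates is covered by two linear subspaces of dimension four of $\Mat_2(\F_p)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that some projection of $H$ does not contain $\PSL_2(\F_p)$. By Dickson's classification \cite[\S2]{Ser}, it lies in a Borel subgroup, or lies in the normalizer of a Cartan subgroup, or has order at most $60$. Its preimage in $\GL_2(\F_p)$ is accordingly covered by one hyperplane, two planes, or $60$ lines. This gives (1).

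Otherwise the commutator subgroup $H'\subset G^+$ projects onto each factor of $G^+$. A subgroup of a finite product of perfect groups which projects onto every pair of factors is the whole product \cite[Lemma~5.2.2]{Rib}. So $H'$ fails to project onto some pair $(i,i')$. By Goursat's lemma, its projection to this pair is the graph of an automorphism of $\PSL_2(\F_p)$. This automorphism is conjugation by some $u\in\PGL_2(\F_p)$.

The projection of $H$ normalizes this graph, and $\PSL_2(\F_p)$ has trivial centralizer in $\PGL_2(\F_p)$. Hence $h_{i'}=uh_iu^{-1}$ for all $h\in H$. Consequently there are $v,w\in\GL_2(\F_p)$ such that every element of $Z$ satisfies $\gamma_{i'}=c\,v\gamma_iw$ for some scalar $c$. The determinants fix $c^2$, which gives (2).
\end{proof}

\subsection{Non-concentration of a single step}

\begin{proposition}\label{prop:spread}
Condition on a regular trajectory. For all but $O(P^{3/5})$ primes $p\in(P,2P]$, the law of the image of $\gamma^j$ in $G$ is spread for every $j$.
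\end{proposition}

\begin{proof}
Fix $j$ and write $q=q_j$, $\gamma=\gamma^j$ and $L_i=L(a_i^{j-1},a_i^j)$. By \eqref{eq:step}, $\deg\gamma_i=q$ and $\|\gamma_i\|\ll q^{0.501}$. Lemma~\ref{lem:pila} and Proposition~\ref{prop:indep} give
\begin{equation}\label{eq:hyper}
\Prob\big(f(\gamma_i)=0\big)\ll q^{0.76-0.98}\ll P^{-1}
\end{equation}
for every nonzero rational form $f$ of degree one or two on $L_i$.

Let $J$ be a set of one or two coordinates, $\gamma_J=(\gamma_i)_{i\in J}$ and $r=|J|+3$. We claim that
\begin{equation}\label{eq:subspace}
\Prob(\gamma_J\in W)\ll P^{-1}
\end{equation}
for every subspace $W\subset\bigoplus_{i\in J}L_i\otimes\Q$ of dimension at most $r-1$. This follows from \eqref{eq:hyper} with a linear form if $W$ fails to project onto some $L_i\otimes\Q$. In the remaining case $J=\{i,i'\}$, and $W$ is the graph of a linear isomorphism $\phi:L_i\otimes\Q\to L_{i'}\otimes\Q$. The quadratic form
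\[
f(x)=\deg\phi(x)-\deg x
\]
is nonzero by Lemma~\ref{lem:distinct}. If $\gamma_J\in W$, then $f(\gamma_i)=q-q=0$. So \eqref{eq:hyper} proves the claim.

Take $r$ independent copies of $\gamma_J\in\Z^{4|J|}$. Let $\delta$ be the greatest common divisor of the $r\times r$ minors of the matrix that they form. Applying \eqref{eq:subspace} to each copy and the span of the preceding ones, we get $\Prob(\delta=0)\ll P^{-1}$. If $\delta\neq0$, then $\delta\ll q^5$, so $\delta$ has $O(\log q)=O(P^{1/10})$ prime factors. Therefore
\[
\sum_{P<p\leq2P}\Prob(p\mid\delta)\ll P^{1/10}.
\]
Outside a set of $O(P^{3/5})$ primes we thus have $\Prob(p\mid\delta)\leq P^{-1/2}$, for all $j$ and $J$.

Let $p$ be such a prime, and identify $L_i/pL_i$ with $\Mat_2(\F_p)$ by \eqref{eq:modl}. If all $r$ copies lie modulo $p$ in a subspace of dimension $r-1$, then $p\mid\delta$. So $\gamma_J\bmod p$ lies in any given subspace of this dimension with probability at most $P^{-1/(2r)}\leq P^{-1/10}$. The determinants of the $\gamma_i\bmod p$ are constant, since $\deg\gamma_i=q$. By Lemma~\ref{lem:cosets}, every coset of a small subgroup has mass at most $60P^{-1/10}$. This is at most $p^{-1/20}$ for large $P$.
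\end{proof}

\subsection{Flattening}
We need two results from the literature. The first is the form of the Balog--Szemer\'edi--Gowers theorem given by Varj\'u \cite[Lemma~15]{Var}, following \cite{BoG}.

\begin{theorem}\label{thm:bsg}
Let $\mu,\mu'$ be probability measures on a finite group and $K>2$. If $\|\mu*\mu'\|_2>\|\mu\|_2^{1/2}\|\mu'\|_2^{1/2}/K$, then there is a symmetric set $S$ with
\[
|S|\ll K^{R}\|\mu\|_2^{-2},\qquad|S^3|\ll K^{R}|S|,\qquad(\tilde\mu*\mu)(S)\gg K^{-R},
\]
where $R$ and the implied constants are absolute.
\end{theorem}

The second is due to Eberhard, Murphy, Pyber and Szab\'o \cite[Theorem~1.2]{EMPS}. It extends the product theorems of Helfgott, Breuillard--Green--Tao and Pyber--Szab\'o.

\begin{theorem}\label{thm:growth}
Let $S$ be a finite nonempty symmetric subset of $\GL_n$ over a field, with $|S^3|\leq K|S|$ and $K\geq2$. There are subgroups $H\trianglelefteq\Gamma\trianglelefteq\langle S\rangle$ such that $S$ is covered by $K^{O_n(1)}$ cosets of $\Gamma$, the group $\Gamma/H$ is nilpotent, and $H\subset S^{O_n(1)}$.
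\end{theorem}

\begin{proposition}\label{prop:flatten}
There is $t=t(s)$ such that, for $p$ large in terms of $s$, any spread measures $m_1,\dots,m_t$ on $G$ satisfy
\[
\|m_t*\dots*m_1\|_2^2\leq p^{1/2}/|G|.
\]
\end{proposition}

\begin{proof}
Let $\kappa>0$ be small in terms of $s$, and put $K=p^\kappa$. Suppose that $\mu$ is spread and that $\mu,\mu'$ satisfy the hypothesis of Theorem~\ref{thm:bsg}. Embed $G$ in $\GL_{3s+3}(\F_p)$ by the adjoint representation, and apply Theorem~\ref{thm:growth} to the resulting set $S$. Some coset $x\Gamma$ has
\[
K^{-O(1)}\ll(\tilde\mu*\mu)(x\Gamma)=\sum_{y\in G}\mu(y)\mu(yx\Gamma).
\]
If $\Gamma$ were small, the right side would be at most $p^{-1/20}$, which is impossible for small $\kappa$ and large $p$. So $\Gamma\supset G^+$. As $G^+$ is perfect and $\Gamma/H$ is nilpotent, $G^+\subset H\subset S^{O(1)}$. The tripling inequality $|S^k|/|S|\leq(|S^3|/|S|)^{k-2}$, valid for $k\geq3$, now gives
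\[
|G|\ll K^{O(1)}|S|\ll K^{O(1)}\|\mu\|_2^{-2}.
\]
For small $\kappa$ this implies $\|\mu\|_2\leq w$, where $w=(p^{1/2}/|G|)^{1/2}$. Since $\|\mu*\mu'\|_2\leq\|\mu\|_2$, we have shown that
\[
\|\mu*\mu'\|_2\leq\max\big(p^{-\kappa}\|\mu\|_2^{1/2}\|\mu'\|_2^{1/2},\ w\big)
\]
whenever $\mu$ is spread.

A convolution of spread measures is spread. By induction, a convolution of $2^k$ spread measures has norm at most $\max(p^{-k\kappa},w)$. As $|G|\leq p^{3s+3}$, we may take $t=2^k$ with $k=\lceil(3s+3)/(2\kappa)\rceil$.
\end{proof}

\section{Proof of Theorem \ref{thm:coupled}}\label{sec:proof}

Condition on a regular trajectory, and let $p\in(P,2P]$ lie outside the exceptional set of Proposition~\ref{prop:spread}. The endpoint $a^t$ is now fixed. For $\xi\in\Pj^1(\F_p)$ and $g=(g_i)\in G$ put
\[
f_i(\xi)=F_i(E_{a_i^t}/\xi),\qquad\Phi(g)=\frac1{p+1}\sum_{\lambda\in\Pj^1(\F_p)}\prod_{i=0}^sf_i(g_i\lambda).
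\]
The mean of $f_i$ is $\bar f_i=T_pF_i(E_{a_i^t})$. The mean of $\Phi$ over $G$ is $\bar\Phi=\prod_i\bar f_i$, and Lemma~\ref{lem:hecke} gives
\begin{equation}\label{eq:mean}
\bar\Phi=\nu(F)+O(\eta).
\end{equation}

The group $\PGL_2(\F_p)$ is doubly transitive on $\Pj^1(\F_p)$. Hence, for $\lambda\neq\lambda'$, the mean of $f_i(g_i\lambda)f_i(g_i\lambda')$ over $g_i$ is $\bar f_i^{\,2}+O(1/p)$. Expanding the square, we find
\begin{equation}\label{eq:variance}
\sum_{g\in G}|\Phi(g)-\bar\Phi|^2\ll|G|/p.
\end{equation}

Let $m$ be the conditional law of the image of $k_p^t=\gamma^t\cdots\gamma^1k_p^0$ in $G$. By Propositions~\ref{prop:indep} and \ref{prop:spread}, it is a translate of a convolution of $t$ spread measures. Proposition~\ref{prop:flatten}, the Cauchy--Schwarz inequality and \eqref{eq:variance} give
\[
\sum_{g\in G}m(g)|\Phi(g)-\bar\Phi|\ll\Big(\frac{p^{1/2}}{|G|}\Big)^{1/2}\Big(\frac{|G|}{p}\Big)^{1/2}=p^{-1/4}.
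\]
By Lemma~\ref{lem:track} and \eqref{eq:mean}, the conditional expectation of
\[
\frac1{p+1}\sum_{\lambda\in\Pj^1(\F_p)}F\big(\bE/(\lambda_1,\dots,\lambda_t,\lambda)\big)
\]
is therefore $\nu(F)+O(\eta)$. Its unconditional expectation is $T_{pQ}F(\bE)$.

It remains to sum over $p$ and average over trajectories. For a regular trajectory, the good primes contribute $O(P\eta)$ and the exceptional primes $O(P^{3/5})$. The irregular trajectories have probability $O(\eta)$ and contribute $O(P\eta)$ in total. Since $P\eta=P^{7/8}$, the theorem follows. \qed

\section{Further refinements}\label{sec:refine}

\subsection{Galois orbits}
Suppose that $E$ is defined over a number field $k$ and has no complex multiplication. For an orbit $\mathcal{O}\subset\cC_N$ of $\mathrm{Gal}(\overline{\Q}/k)$, let $\mu_{\mathcal{O}}$ be the image under $\red$ of the uniform probability measure on $\mathcal{O}$.

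\begin{cor}\label{cor:galois}
For every test function $F$ and all large $X$,
\[
\sum_{N\leq X}\ \max_{\mathcal{O}\subset\cC_N}|\mu_{\mathcal{O}}(F)-\nu(F)|\ll_{E,k}\frac{X(\log\log X)^A}{\log X}.
\]
\end{cor}

\begin{proof}
By Serre's theorem \cite{Ser}, the Galois image is open in $\GL_2(\widehat{\Z})$. Let $I$ be its index. It contains the factor $\GL_2(\Z_\ell)$ for all large $\ell$. Let $N=pQM'$ be admissible, factored as in Section~\ref{sec:deduction}, with $X$ large. Then every orbit has the form $\mathcal{O}'\times\cC_{pQ}$, where $\mathcal{O}'\subset\cC_{M'}$ and $|\mathcal{O}'|\geq|\cC_{M'}|/I$. Hence $|\mu_{\mathcal{O}}(F)-\nu(F)|\leq I\Delta(p,M)$, with $\Delta$ as in \eqref{eq:Delta}. We conclude by \eqref{eq:admissible} and Lemma~\ref{lem:anatomy}, as before.
\end{proof}

\subsection{A rate for almost all degrees}
A larger exceptional set allows a smaller error.

\begin{cor}
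Let $F$ be a test function. For all but $O(X(\log X)^{-1/3})$ integers $N\leq X$,
\[
|\mu_N(F)-\nu(F)|\leq\exp\big(-\tfrac1{16}\sqrt{\log X}\big).
\]
\end{cor}

\begin{proof}
Take $z=\exp(\sqrt{\log X})$. By \eqref{eq:admissible}, the error exceeds $z^{-1/16}$ for $O(Xz^{-1/16})$ admissible $N$. The other $N$ are counted by Lemma~\ref{lem:anatomy}.
\end{proof}

\begin{remark}
Some hypothesis on the places is necessary. If two embeddings of $\overline{\Q}$ into the same $\overline{\Q}_p$ agree on a field of definition of $E$ and of all its torsion points, they give the same reduction of every $E/C$. In the proof, it is Lemma~\ref{lem:distinct} that fails.
\end{remark}

\end{document}
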